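\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\bsigma}{\overline{\sigma}}
\renewcommand{\hat}{\widehat}

\begin{document}

\title[Metrics without conjugate points]{Disconnecting the space of metrics without conjugate points by cut-and-paste topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every closed, negatively curved manifold of dimension $d\ge4$, the negatively curved metrics meet infinitely many components of the space of metrics without conjugate points. In particular the spaces of negatively curved, of non-positively curved, and of Anosov metrics are all disconnected. For the first two spaces, Farrell and Ontaneda proved this when $d\ge10$. We also show that for $d\ge5$ all of these spaces have infinite rank in homotopy degree $d-4$. The obstructions come from Gauss maps built out of geodesic segments, and we evaluate them with the cohomological surgery method of Kuperberg and Thurston.
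\end{abstract}
\maketitle

\section{Introduction}

In this article we use configuration space invariants to show that certain Riemannian metrics cannot be deformed into each other. Throughout, $M$ is a closed, connected, smooth manifold of dimension $d\ge4$ that admits a metric of negative sectional curvature. We write $\cC(M)$ for the space of smooth Riemannian metrics on $M$ without conjugate points, with the $C^\infty$ topology.

The problem list of Burns and Katok \cite[Question 7.1]{BK} asks whether the negatively curved metrics on a closed manifold form a path-connected space. On a surface they do \cite{Hamilton}. Farrell and Ontaneda \cite{FO1} showed that they never do in dimension $10$ or more. We settle the question in every dimension $d\ge4$, and in a stronger form: our metrics cannot be joined even by a path that acquires some positive curvature, so long as it acquires no conjugate points.

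\begin{theorem}\label{th:components}
There are diffeomorphisms $\psi_1,\psi_2,\ldots$ of $M$, each homotopic to the identity, such that for every $g\in\cC(M)$ the metrics
\[ g,\quad (\psi_1)_*g,\quad (\psi_2)_*g,\quad\ldots \]
lie in pairwise distinct connected components of $\cC(M)$.
\end{theorem}

Recall that a metric is \emph{Anosov} if its geodesic flow is. Negatively curved metrics are Anosov \cite{Anosov}, and Anosov metrics have no conjugate points \cite{Klingenberg}.

\begin{corollary}\label{c:five}
Every non-empty, $\Diff(M)$-invariant subspace of $\cC(M)$ has infinitely many components. This applies to the spaces of metrics with negative curvature, with non-positive curvature, without focal points, with Anosov geodesic flow, and without conjugate points.
\end{corollary}

Another reading of Theorem~\ref{th:components} is that the mapping torus of $\psi_i$, although fiber homotopy trivial, has no continuous family of metrics without conjugate points on its fibers.

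The obstruction that we use for $d=4$ is an integer. In higher dimensions it moves to a higher homotopy group.

\begin{theorem}\label{th:rank}
Let $d\ge5$. There are based maps $\psi^p:S^{d-4}\to\Diff(M)$ for $p\ge2$, and for every $g\in\cC(M)$ there are homomorphisms
\[ \Theta_{n,3n}:\pi_{d-4}(\cC(M),g)\to\Z \qquad (n\ge2), \]
such that the value of $\Theta_{n,3n}$ on the sphere $s\mapsto(\psi^p_s)_*g$ is $\pm1$ if $n=p$ and $0$ otherwise. Thus for each space in Corollary~\ref{c:five} and each base point, the abelianization of $\pi_{d-4}$ has infinite rank.
\end{theorem}

The method comes from the work of Kuperberg and Thurston \cite{KT} on Kontsevich's invariants of homology 3-spheres \cite{Kontsevich}. They define an invariant as the degree of a Gauss map, and they treat the propagator as a cohomology class on a space of pairs of points. To compute the effect of a surgery that acts trivially on homology, they glue the old and the new piece into a closed ``bubble'' and extend the propagator over it. The change in the invariant is then a contraction of cup products on bubbles with linking numbers.

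We apply this as follows. Fix a deck transformation $t$ of the universal cover of $M$. A metric without conjugate points joins each point $x$ to $tx$ by a unique geodesic, and this geodesic avoids the rest of the orbit of $x$. So we can record the direction from $t^kx$ to a point that moves along it. One such direction yields an invariant in $\Z/2$, which proves Theorem~\ref{th:components} for $d\ge5$. Two such directions yield an integer, which proves the case $d=4$ and Theorem~\ref{th:rank}. The integer is a theta graph invariant in which the geodesic takes the place of one of the three propagators. Under surgery, the two invariants detect respectively a Steenrod square and a triple cup product on the bubble. No pseudoisotopy theory is used, so there is no stable range.

\subsection{Related work and further directions}

The closest results are those of Farrell and Ontaneda. In \cite{FO1} they found infinitely many components of the space of negatively curved metrics for $d\ge10$, together with torsion in some of its higher homotopy groups. In \cite{FO2} they extended this to non-positive curvature. Their obstruction is a topological pseudoisotopy of $S^1\times S^{d-2}$, which they trivialize with the normal exponential map of a closed geodesic. It may be possible to combine that argument with newer results on pseudoisotopies in low dimensions. But it relies on convexity, and a closed geodesic of an Anosov metric can have focal points. As far as we know, Corollary~\ref{c:five} is new for negative and non-positive curvature when $4\le d\le9$, and for Anosov metrics and metrics without conjugate points in every dimension. Bustamante, Farrell and Jiang \cite{BFJ} found rational homotopy in a different space, the Teichm\"uller space of negatively curved metrics on suitable hyperbolic manifolds.

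Several ingredients are borrowed. Implanting a diffeomorphism near a closed geodesic and studying it in the corresponding cyclic cover is an idea of Farrell and Jones \cite{FJ}, also used in \cite{FO1}. Our Borromean vertex is a version of Watanabe's surgery of type II \cite{Watanabe1}, and the families that it yields are modelled on his theta graph diffeomorphisms \cite{Watanabe2} and on the barbells of Budney and Gabai \cite{BG1}. Budney and Gabai detect diffeomorphisms by their action on a family of arcs, and they showed in this way that closed hyperbolic 4-manifolds have infinitely generated mapping class groups \cite{BG2}. We use a different family of arcs, one that every metric in $\cC(M)$ supplies. Equivariant propagators appear in work of Lescop \cite{Lescop} and in \cite{Watanabe2}. Our diffeomorphisms for $d\ge5$ presumably come from the second obstruction of Hatcher and Wagoner \cite{HW}, but we neither prove nor use this.

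The question of Burns and Katok is not answered here in dimension 3. Also, as in \cite{FO1}, the metrics that we separate are isometric to each other, so we make no claim about the quotient $\cC(M)/\Diff(M)$.

\section{Homological conventions}

Coefficients are in $\Z$ unless we say otherwise. We do not track signs, because our one computation over $\Q$ has only one non-zero term. Maps are approximated by smooth ones when we need transversality.

Let $A$ be a space with a closed subspace $A_0$. Let $\beta_s$, for $s\in S^{m-1}$, be a family of homeomorphisms of $A$ that fix $A_0$ pointwise, with the identity at the base point. (If $m=1$, this amounts to a single homeomorphism.) We form $\hat A$ by attaching $D^m\times A$ to $A$ with the identifications
\[ (s,x)\sim\beta_s(x)\quad(s\in S^{m-1}),\qquad (s,x)\sim x\quad(x\in A_0), \]
and we write $[s,x]$ for the image of $(s,x)$. This is the bundle over $S^m$ with clutching function $\beta$, except that $S^m\times A_0$ is collapsed to $A_0$. It is the analogue for families of the bubble wrap of \cite{KT}. An invariant subspace $A'\subset A$ gives a subspace $\hat{A'}\subset\hat A$. Our pairs will be built from manifolds with corners, so excision gives
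\begin{equation}\label{e:shift}
H_i(\hat A,A)\cong H_{i-m}(A,A_0),
\end{equation}
and likewise in cohomology.

\section{Path systems}

\subsection{Behavior at infinity}

Let $X=\R^d$, with basis $e_1,\ldots,e_d$ and first coordinate $x_1$. Let $r(x)$ be the distance from $x$ to the $e_1$-axis, and put
\[ t(x)=x+e_1,\qquad N=X/\langle t\rangle=S^1\times\R^{d-1},\qquad I=[0,1]. \]
A \emph{path system} is a continuous map $\sigma:X\times I\to X$ that commutes with $t$ and satisfies
\[ \sigma(x,0)=x,\qquad \sigma(x,1)=tx,\qquad \sigma(x,u)\ne t^jx\quad(j\in\Z\setminus\{0,1\}). \]
The difference $\bsigma(x,u)=\sigma(x,u)-x$ is then defined on $N\times I$. A homeomorphism $\varphi$ of $X$ that commutes with $t$ acts on path systems by
\[ (\varphi\sigma)(x,u)=\varphi(\sigma(\varphi^{-1}x,u)). \]

We say that $\sigma$ is \emph{flat at infinity} if, for some $r_0$, we have $\bsigma(x,u)=ue_1$ whenever $r(x)\ge r_0$. It is \emph{tame} if, for some $r_0$, the point $\bsigma(x,u)$ lies in
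\[ \Omega=\R^d\setminus\{ve_1: v\le-1\text{ or }v\ge2\} \]
whenever $r(x)\ge r_0$. In a compact family or a homotopy we require a common $r_0$.

The set $\Omega$ is star-shaped about $ue_1$ for each $u\in I$. So we can \emph{flatten} a tame system by replacing $\bsigma$ with $(1-\chi(x))\bsigma+\chi(x)ue_1$, where $\chi:N\to I$ is $0$ for $r\le r_0$ and $1$ for large $r$. This is a homotopy through tame systems. It applies to compact families, and the result is unique up to homotopy through systems that are flat at infinity.

\subsection{The path system of a metric}

Fix a negatively curved metric $g_0$ on $M$. Choose a non-trivial element $t\in\pi_1(M)$ that preserves orientation and is not a proper power. (Such an element exists even if $M$ is not orientable. By \cite{Margulis}, the number of closed geodesics of length at most $L$ has the same exponential growth rate $h>0$ in $M$ and in its orientation cover, while the proper powers have rate at most $h/2$.) The stabilizer in $\pi_1(M)$ of the $g_0$-axis of $t$ is cyclic, so it is $\langle t\rangle$.

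The normal bundle of the axis has a $t$-invariant orthonormal frame. We use the normal exponential map to identify the universal cover of $M$ with $X$, scaling $x_1$ so that $t$ acts as above. Then $r$ is the $g_0$-distance to the axis, and $x_1$ is constant along each perpendicular to the axis. By Rauch comparison, $|dx_1|_{g_0}\to0$ uniformly as $r\to\infty$.

If $g\in\cC(M)$, then the exponential maps of its lift to $X$ are diffeomorphisms. Hence two points of $X$ are joined by exactly one $g$-geodesic, and every $g$-geodesic is minimizing. Let $\sigma_g(x,\cdot)$ be the $g$-geodesic from $x$ to $tx$, with constant speed. The next lemma is the classical corner-cutting argument.

\begin{lemma}\label{l:geodesic}
The map $\sigma_g$ is a path system, and it is jointly continuous in $(g,x,u)$.
\end{lemma}

\begin{proof}
If $g_i\to g$ and $y_i\to y$, then the paths $\sigma_{g_i}(y_i,\cdot)$ are equicontinuous. Any limit is a minimizing $g$-geodesic with constant speed, so it is $\sigma_g(y,\cdot)$. This proves continuity.

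Let $\ell$ be the $g$-distance from $x$ to $tx$. Suppose that $y=t^jx$ lies on the segment between them, with $j\ne0,1$. Then $y$ is an interior point of the segment. The broken path from $y$ to $tx$ to $ty$ has length $\ell$, which is also the distance from $y$ to $ty$. So it has no corner at $tx$. It follows that the translates of the segment form a geodesic line, on which $t$ acts as translation by $\ell$. This line is embedded, and $t^jx$ lies on it at parameter $j\ell\notin[0,\ell]$, a contradiction.
\end{proof}

\begin{lemma}\label{l:tame}
Let $g\in\cC(M)$ be $L$-bi-Lipschitz to $g_0$. Let $\varphi$ be a homeomorphism of $X$ that commutes with $t$ and moves each point a $g_0$-distance of at most $L$. Then $\varphi\sigma_g$ is tame, with $r_0$ depending only on $L$.
\end{lemma}

\begin{proof}
Distances in this proof refer to $g_0$. By the stability of quasi-geodesics \cite[Theorem III.H.1.7]{BH}, the path $(\varphi\sigma_g)(x,\cdot)$ stays within a bounded distance of the $g_0$-geodesic from $x$ to $tx$. Geodesic quadrilaterals are thin, so the path stays within some distance $R=R(L)$ of the two perpendiculars from $x$ and $tx$ to the axis. On these perpendiculars, $x_1$ takes the values $x_1(x)$ and $x_1(x)+1$.

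Suppose that the path contains $y=x+ve_1$. Since $r(y)=r(x)$, the number $v$ differs from $0$ or from $1$ by at most
\[ R\sup_{r\ge r(x)-R}|dx_1|. \]
This is less than $1$ when $r(x)$ is large, and then $-1<v<2$.
\end{proof}

Thus a compact family in $\cC(M)$ determines, up to homotopy, a family of path systems that are flat at infinity. Moreover, the homotopy class of the flattening of $\sigma_g$ is a locally constant function of $g$. Indeed, nearby metrics can be flattened with the same $\chi$. The results agree outside of a compact subset of $N$ and are uniformly close on it, so they are linearly homotopic.

\section{Existence of the invariants}

In this section all path systems are flat at infinity. For $k\ge2$, define a Gauss map
\[ G_k:N\times I\to S^{d-1},\qquad G_k(x,u)=\frac{\bsigma(x,u)-ke_1}{|\bsigma(x,u)-ke_1|}. \]
It is the Euclidean direction from $t^kx$ to $\sigma(x,u)$. It equals $-e_1$ when $u\in\partial I$ and when $r(x)$ is large.

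\subsection{One direction}

Let $\tau:X\to\R$ be a smooth function with $\tau(tx)=\tau(x)+1$, such that $\tau=x_1$ for large $r$. Take a regular value of
\[ (\tau,G_k):N\times I\to S^1\times S^{d-1} \]
whose second coordinate is not $-e_1$. Its preimage is a closed, normally framed 1-manifold in $N\times I$, which is parallelized by the Euclidean coordinates. We let
\[ \eta_k(\sigma)\in\Omega_1^{\mathrm{fr}}\cong\Z/2 \]
be its framed bordism class. The choices of $\tau$ form a convex set. So $\eta_k(\sigma)$ is independent of all choices, and it depends only on the homotopy class of $\sigma$.

\subsection{Two directions}

Let $2\le k<l$, and let $\sigma_s$ be a family of path systems with $s\in S^{d-4}=\partial D^{d-3}$. (For $d=4$ this is a pair of systems, counted with opposite signs.) Consider the map
\begin{align*}
S^{d-4}\times N\times\{0\le u\le u'\le1\}&\to S^{d-1}\times S^{d-1},\\
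(s,x,u,u')&\mapsto\bigl(G_k(s,x,u),\,G_l(s,x,u')\bigr).
\end{align*}
Both sides have dimension $2d-2$. Let $E_+$ and $E_-$ be the open hemispheres centered at $e_2$ and $-e_2$. The preimage of $E_+\times E_-$ misses the faces $u=0$ and $u'=1$ and the region where $r$ is large. It also misses the face $u=u'$, where the $e_2$-components of $G_k$ and $G_l$ have the same sign. So the map has a degree over $E_+\times E_-$, which we call $\Theta_{k,l}(\sigma)$.

This integer is a homotopy invariant of the family. It vanishes on constant families, and for $d\ge5$ it is additive under concatenation of based spheres.

To express it as a cup product, choose a compact solid torus $N_0=\{r\le r_0\}\subset N$ outside of which the family is flat, and put
\[ Z=D^{d-3}\times N_0\times I,\qquad P=\R^d\setminus\{ke_1,le_1\}. \]
Let $f:\partial Z\to P$ be $\bsigma_s(x,u)$ on the face $s\in S^{d-4}$ and $ue_1$ on the other faces. Since $Z\cong S^1\times D^{2d-3}$, the cohomology of $(Z,\partial Z)$ lies in degrees $2d-3$ and $2d-2$, both greater than $d$. So the two standard generators of $H^{d-1}(P)$ extend uniquely to classes $a_k,a_l$ on $P\cup_fZ$, and $H_{2d-2}(P\cup_fZ)$ is generated by $[Z]$.

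\begin{lemma}\label{l:cup}
$\Theta_{k,l}(\sigma)=\pm\langle a_ka_l,[Z]\rangle$.
\end{lemma}

\begin{proof}
Represent the generators on $P$ by pulling back top-degree forms of integral $1$, supported in $E_+$ and $E_-$, under radial projection from $ke_1$ and $le_1$. Their product vanishes identically. Extend their pull-backs by $f$ to closed forms $\alpha_k$ and $\alpha_l$ on $Z$. Then $\langle a_ka_l,[Z]\rangle=\int_Z\alpha_k\wedge\alpha_l$. Apply Stokes' theorem to $\alpha_k(s,x,u)\wedge\alpha_l(s,x,u')$ on $D^{d-3}\times N_0\times\{u\le u'\}$. The face $u=u'$ contributes this integral, the face $s\in S^{d-4}$ contributes the degree, and the form vanishes on the other faces.
\end{proof}

\section{Surgeries}

\subsection{Torelli families and their bubbles}

Let $V$ be a compact, oriented $d$-manifold with torsion-free homology. Let $\beta_s$, for $s\in S^{m-1}$, be a based family of diffeomorphisms of $V$ that are the identity near $\partial V$. The space $\hat V$ formed from the pair $(V,\partial V)$ is the \emph{bubble} of $\beta$. It is homeomorphic to the closed manifold
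\[ Y\cup(D^{m+1}\times\partial V), \]
where $Y$ is the bundle over $S^m$ with clutching function $\beta$.

We call $\beta$ a \emph{Torelli family} if $H_*(V)\to H_*(\hat V)$ is injective. The groups $H_*(\hat V,V)$ are free by \eqref{e:shift}. So in this case the long exact sequences of $(\hat V,V)$ break into split short exact sequences, with any coefficients. A class $\kappa\in H^*(\hat V)$ that vanishes on $V$ then comes from a unique class in $H^{*-m}(V,\partial V)$. We denote the Lefschetz dual of that class by
\[ c(\kappa)\in H_*(V). \]
Its image in $H_*(\hat V)$ is the Poincar\'e dual of $\kappa$, up to sign.

\begin{lemma}\label{l:vertex}
Let $m\ge1$ and $1\le e\le d-3$. Let $F\subset\R^{d-e}$ be a compact, connected submanifold of codimension $0$ with torsion-free homology, and let $h:S^{m+e}\to F$ be null-homologous. Let $B\subset\Int F$ be a small ball, and put
\[ V=(F\setminus\Int B)\times D^e,\qquad S'=\partial B\times\{0\}. \]
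Then $V$ has a Torelli family over $S^{m-1}$ whose bubble bounds a manifold
\[ Q\simeq F\cup_hD^{m+e+1}. \]
The inclusion $V\to Q$ is homotopic to the projection to $F$. The cohomology class of the attached cell restricts to a class $\kappa$ on $\hat V$ with $c(\kappa)=\pm S'$.
\end{lemma}

\begin{proof}
Center $B$ at the origin, and write $S^{m+e}=\partial(D^{m+1}\times D^e)$. We may assume that $h$ is smooth, that it is $0$ near $D^{m+1}\times\partial D^e$ and near $\{s_0\}\times D^e$ for a base point $s_0\in S^m$, and that $h+B\subset\Int F$. Let
\[ Y=\{(s,w,q)\in S^m\times F\times D^e: w\notin h(s,q)+\Int B\}. \]
This is a bundle over $S^m$ with fiber $V$ over $s_0$. We trivialize its boundary by the identity on $\partial(F\times D^e)$, and by translation by $h$ on $\partial B\times D^e$. Let $\beta$ be a clutching function.

The bubble $Y\cup(D^{m+1}\times\partial V)$ is the result of surgery on $\partial(D^{m+1}\times D^e\times F)$ along the graph of $h$, framed by translation. So it bounds
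\[ Q=(D^{m+e+1}\times F)\cup(D^{m+e+1}\times B), \]
where the handle is attached by $(z,w)\mapsto(z,h(z)+w)$. The belt sphere of the handle is $S'$. The class of the attached cell is dual to the cocore, so its restriction $\kappa$ is dual to $S'$.

It remains to check the Torelli property. We have $H_*(V)=H_*(F)\oplus\Z S'$. Since $h$ is null-homologous, the first summand injects into $H_*(Q)$, where $S'$ dies. For the same reason $Q$ has a cycle that runs once over the handle. If a non-zero multiple of $S'$ bounded in $\partial Q$, then that multiple of the cocore would close up to a second cycle in $Q$, and the two cycles would have a non-zero intersection number. But $Q$ embeds in $S^{m+e+1}\times\R^{d-e}$, as one sees by enlarging $F$ and $B$ to $\R^{d-e}$ and undoing the translation. Hence it embeds in the Euclidean space of its own dimension, and all such intersection numbers vanish.
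\end{proof}

We need two cases.

\begin{example}[The Hopf vertex, $d\ge5$]
Take $m=1$, $e=2$ and $F=S^2\times D^{d-4}$, and let $h$ be the Hopf map. Then
\[ V\cong(S^2\times D^{d-2})\,\natural\,(S^{d-3}\times D^3), \]
with core spheres $S$ and $S'$, and $Q\simeq\mathbb{CP}^2$. The generator of $H^2(Q)$ restricts to a class $b\in H^2(\hat V)$ that is $1$ on $S$ and $0$ on $S'$. Modulo $2$,
\begin{equation}\label{e:hopf}
c(\Sq^2b)=S'.
\end{equation}
\end{example}

\begin{example}[The Borromean vertex, $d\ge4$]
Take $m=d-3$ and $e=1$. Let $F$ be a standard regular neighborhood of $S^1\vee S^{d-2}$ in $\R^{d-1}$, and let $h$ be the Whitehead product. Then
\[ V\cong(S^1\times D^{d-1})\,\natural\,(S^{d-2}\times D^2)\,\natural\,(S^{d-2}\times D^2), \]
with cores $C$, $S$ and $S'$, and $Q\simeq S^1\times S^{d-2}$. The homology of $(V,\partial V)$ begins in degree $2$, so that of $(\hat V,V)$ begins in degree $d-1$. Hence the cohomology of $\hat V$ in degrees at most $d-2$ has a basis $1,a,b,b'$ dual to a point, $C$, $S$ and $S'$. The classes $a$ and $b$ come from $Q$, and $c(ab)=\pm S'$. So $\langle abb',[\hat V]\rangle=\pm1$, which means that
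\begin{equation}\label{e:borromean}
c(bb')=\pm C.
\end{equation}
\end{example}

In both cases $V$ is homotopy equivalent to a wedge of spheres. So Steenrod squares, and products of classes of positive degree, vanish on $V$.

\subsection{Placements}

A \emph{placement} of $V$ is an embedding $V\subset X$ whose translates $V_j=t^jV$ are disjoint. Subscripts on subsets of $X$ will denote translates in the same way. We put
\[ \bV=\bigcup_jV_j,\qquad O=X\setminus\Int\bV. \]
Applying $\beta_s$ in every $V_j$, and the identity on $O$, gives diffeomorphisms $\varphi_s$ of $X$ that commute with $t$.

For the Hopf vertex and an integer $p\ge1$, let $S$ and $S'_p$ be a standard Hopf link in a small ball. Join $S$ to $S'$ by an arc in general position, and take a thin regular neighborhood. We call this a placement of \emph{type $p$}. The only non-zero linking numbers between cycles in different translates of $V$ are those of $S_j$ with $S'_{j+p}$, which are $\pm1$.

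For the Borromean vertex and integers $0<p<q$, let $S$ and $S'$ bound small, disjoint, flat $(d-1)$-balls $D$ and $D'$. Let $C$ be a circle that crosses $D_p,D'_q,D_p,D'_q$ in this order, with signs $+,+,-,-$, and otherwise misses all translates of the balls. Join a point of $C$ to $S$ and to $S'$ by arcs whose interiors miss these translates too. In general position the resulting spine is embedded and disjoint from its translates. We call a thin regular neighborhood of it a placement of \emph{type $(p,q)$}.

In either case, we assign the same type to the image of the placement under a diffeomorphism that commutes with $t$.

\begin{lemma}\label{l:brunnian}
A placement of type $(p,q)$ has the following properties.
\begin{enumerate}
\item Cycles in different translates of $V$ have linking number $0$.
\item If $i,k,l$ are distinct and $\{i,k,l\}$ is not a translate of $\{0,p,q\}$, then $C_i$, $S_i$ and $S'_i$ are null-homotopic in $X\setminus(V_k\cup V_l)$.
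\item In $X\setminus(V_p\cup V_q)$, the spheres $S$ and $S'$ are null-homotopic, while $C$ is a commutator of meridians of $S_p$ and $S'_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement of finitely many of the spheres has a free fundamental group generated by meridians. Since $d\ge4$, removing arcs and circles does not change it. In this group $C_i$ is the commutator of the meridians of $S_{i+p}$ and $S'_{i+q}$, so it is trivial if either sphere is absent. This proves all of the claims about circles, including (1).

The ball $D_i$ meets no other spine except in the circle $C_{i-p}$, and $D'_i$ meets only $C_{i-q}$. This proves (3). It also proves (2) for $S_i$, unless $i-p$ is $k$ or $l$. Say that $i=k+p$. Then $l\ne k+q$ by hypothesis, so $C_k$ is null-homotopic in the complement of $S_i,S_k,S'_k,S_l,S'_l$. By general position it can be moved off $D_i$ by an isotopy that fixes $S_i$ and the rest of the spines of $V_k$ and $V_l$. By isotopy extension, $S_i$ bounds a ball in the complement of these two spines. The argument for $S'_i$ is the same.
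\end{proof}

\section{Properties}

In the first three subsections, $\sigma$ is any path system that is flat at infinity.

\subsection{Surgery on a Hopf vertex}

\begin{proposition}\label{p:eta}
Let $d\ge5$, let $k,p\ge3$ be odd, and let $\varphi$ come from a Hopf vertex placed with type $p$. Then $\eta_k(\varphi\sigma)-\eta_k(\sigma)$ is $1$ if $k=p$ and $0$ otherwise.
\end{proposition}

\begin{proof}
Choose $\tau$ to equal $j$ on $V_j$, and let $\Lambda\subset X$ be its level set at a regular value between $0$ and $1$. Then $\Lambda$ misses $\bV$, and it separates the $V_j$ with $j\le0$ from those with $j>0$. Both values of $\eta_k$ can be computed on $\Lambda\times I$. Let
\[ A=\{(x,y)\in\Lambda\times X: y\ne t^kx\}, \]
with the homeomorphism $1\times\varphi$ and the fixed subspace $\{y\in O\}$. Thus $\hat A$ is obtained from $A$ by attaching $\Lambda\times\hat V_j$ along $\Lambda\times V_j$ for each $j$. Since $\varphi$ fixes $\Lambda$, the map
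\begin{equation}\label{e:homotopy}
D^1\times\Lambda\times I\to\hat A,\qquad (s,x,u)\mapsto[s,(x,\sigma(x,u))]
\end{equation}
is a homotopy between $(x,\sigma(x,u))$ and $(x,(\varphi\sigma)(x,u))$. It is stationary for $u\in\partial I$ and for large $r$.

Let $G:A\to S^{d-1}$ be the direction from $t^kx$ to $y$, and let $\omega$ be the pull-back of the generator. Choose $b'\in H^{d-3}(\hat V)$ to be $0$ on $S$ and $1$ on $S'$. On $\Lambda\times V_j$ we have
\[ \omega=\lambda\otimes b+\lambda'\otimes b'+\lambda''\otimes1, \]
where, up to sign, $\lambda$ and $\lambda'$ are the linking numbers with $S_{j-k}$ and $S'_{j-k}$. We extend $\omega$ to $\Lambda\times\hat V_j$ by the same formula. This extends $G$ to a map of pairs
\[ (\hat A,A)\to(K(\Z,d-1),S^{d-1}). \]

The target pair is $d$-connected, and its next homotopy group is $\pi_d(S^{d-1})=\Z/2$. The obstruction to compressing a map into $S^{d-1}$ is $\Sq^2$ of the fundamental class, viewed as a relative class. So we can compress \eqref{e:homotopy} into $S^{d-1}$, relative to the boundary and to large $r$, outside of finitely many balls. The preimage of a regular value is then a framed cobordism that relates our two 1-manifolds to framed circles on the boundaries of these balls. Hence $\eta_k(\varphi\sigma)-\eta_k(\sigma)$ is the value on \eqref{e:homotopy} of the relative class
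\[ \Sq^2\omega\in H^{d+1}(\hat A,A;\Z/2)=\prod_jH^{d+1}(\Lambda\times(\hat V_j,V_j);\Z/2). \]

By the Torelli property, each factor injects into absolute cohomology, where we can use the Cartan formula. All of the classes in $\omega$ are integral, so $\Sq^1$ kills them. Also $\Sq^2$ kills $\lambda$, $\lambda'$ and $\lambda''$, because $\Sq^2\omega$ vanishes on $\Lambda\times V_j$. So the $j$th component is
\[ \lambda\otimes\Sq^2b+\lambda'\otimes\Sq^2b'. \]

Let $J$ be the projection to $X$ of $\sigma^{-1}(S'_j)\subset X\times I$. It is a compact chain with boundary $S'_j+S'_{j-1}$ modulo $2$. By \eqref{e:hopf}, the first term evaluates to the linking number of $S_{j-k}$ with the cycle $J\cap\Lambda$. Consider the part of $J$ on the side of $\Lambda$ opposite to $S_{j-k}$. It is a homology, disjoint from $S_{j-k}$, between $J\cap\Lambda$ and those of $S'_j$ and $S'_{j-1}$ that lie on that side. Now $\Lambda$ separates $V_{j-k}$ from $V_j$ for exactly $k$ values of $j$, and from $V_{j-1}$ for exactly $k-1$ values. So the first terms add up to
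\[ k\,\delta_{k,p}+(k-1)\,\delta_{k-1,p}\equiv\delta_{k,p}\pmod2. \]
In the same way, the second term is a sum of linking numbers of $S'_{j-k}$ with cycles in $V_j$ and $V_{j-1}$. These vanish, because the only other translate that $S'_{j-k}$ links is $V_{j-k-p}$.
\end{proof}

\subsection{A propagator on the bubble wrap}

In this subsection and the next, coefficients are in $\Q$. We fix a Borromean vertex placed with type $(p,q)$, so that $m=d-3$. Now both points of a pair may enter a bubble. Put
\[ W=(X\times X)/\langle t\rangle,\qquad W_O=(O\times O)/\langle t\rangle, \]
where $t$ acts diagonally. Form $\hat W$ from the pair $(W,W_O)$ and the family $\varphi_s\times\varphi_s$. The subspaces
\[ \Delta_j=\{(x,y):y=t^jx\},\qquad K_j=\Delta_j\cup(V\times V_j) \]
of $W$ are invariant, and the $K_j$ are pairwise disjoint. The space $W\setminus\Delta_k$ is homotopy equivalent to $S^1\times S^{d-1}$. Its \emph{Gauss class} is the pull-back of the generator of $H^{d-1}(S^{d-1})$ by the direction from $t^kx$ to $y$.

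\begin{lemma}\label{l:propagator}
For each $k$ there is a class
\[ \omega_k\in H^{d-1}\Bigl(\hat W\setminus\hat\Delta_k,\ \bigcup_{j\ne k}\hat K_j\Bigr) \]
that restricts to the Gauss class on $W\setminus\Delta_k$.
\end{lemma}

\begin{proof}
By translating $y$ we may assume that $k=0$. Put $A=W\setminus\Delta_0$ and $U=W_O\setminus\Delta_0$. Then $H_{d-1}(A)$ is spanned by a small sphere $\Sigma$ that links the diagonal, and we can take $\Sigma\subset U$. By \eqref{e:shift} there is an exact sequence
\[ H_3(A,U)\to H_{d-1}(A)\to H_{d-1}(\hat A)\to H_2(A,U). \]
Since $\Sigma\subset U$ and the diagonal has codimension at least $4$, we have $H_i(A,U)=H_i(W,W_O)$ for $i\le3$. The module
\[ \widetilde H_*(O)\cong\bigoplus_jH_{*+1}(V_j,\partial V_j) \]
is free over $\Q[t^{\pm1}]$ and begins in degree $1$. Hence $H_*(X\times X,O\times O)\cong\widetilde H_{*-1}(O\times O)$ is also free, and $H_*(W,W_O)$ is its module of coinvariants. It follows that $H_3(A,U)$ is spanned by products, in either order, of a relative cycle of $(V,\partial V)$ and a cycle in $\Int O$. It also follows that
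\[ H_2(A,U)=H_2((V,\partial V)\times\mathrm{pt})\oplus H_2(\mathrm{pt}\times(V,\partial V)). \]

By the Torelli property, each such product lifts to a cycle in $\hat V\times\Int O$ or in $\Int O\times\hat V$. So the first map in the sequence is zero, the last is onto, and
\[ H_{d-1}(\hat A)=\Q\Sigma\oplus H_{d-1}(\hat V\times\mathrm{pt})\oplus H_{d-1}(\mathrm{pt}\times\hat V). \]
Since $O$ is connected, the point may lie anywhere in $O\setminus\partial V$. Extend the Gauss class to a class $\omega$ on $\hat A$ that is $0$ on the last two summands.

We must check that $\omega$ vanishes on $H_{d-1}(\hat K_j)$ for $j\ne0$. The group
\[ H_{d-1}(\hat K_j,K_j)\cong H_2(V\times V_j,\partial V\times\partial V_j) \]
is spanned by products of a relative 2-cycle and a boundary point, because $H_i(V,\partial V)=0$ for $i<2$. These lift to the cycles on which we set $\omega=0$. Next, the group $H_{d-1}(K_j,V\times V_j)\cong H_{d-1}(N,V)$ injects into $H_{d-2}(V)$, and so into $H_{d-2}(V\times V_j)$. Therefore $H_{d-1}(K_j)$ is spanned by $H_{d-1}(V\times V_j)$. There $\omega$ measures linking numbers, which vanish by Lemma~\ref{l:brunnian}(1).
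\end{proof}

\subsection{Surgery on a Borromean vertex}

\begin{proposition}\label{p:theta}
Let $d\ge4$ and $n,p\ge2$. Let $\varphi_s$, for $s\in S^{d-4}$, come from a Borromean vertex placed with type $(p,3p)$. Then the value of $\Theta_{n,3n}$ on the family $\varphi_s\sigma$ is $\pm1$ if $n=p$ and $0$ otherwise.
\end{proposition}

\begin{proof}
Put $k=n$ and $l=3n$, and write $\Theta$ for the value in question. Let
\[ W'=W\setminus(\Delta_k\cup\Delta_l),\qquad \Delta=\Delta_0\cup\Delta_1,\qquad K=\bigcup_jK_j. \]

\emph{Step 1: The degree is a product of two propagators.}
The map $(x,y)\mapsto(x,y-x)$ identifies $(W',\Delta)$ with $N\times(P,\{0,e_1\})$. So this pair has no homology above degree $d$, and $H^{d-1}(W',\Delta)=H^{d-1}(P)$. Choose $N_0$ large enough to contain $V$ in its interior, and define
\[ \Gamma:Z\to\hat{W'},\qquad \Gamma(s,x,u)=[s,(x,\sigma(x,u))]. \]
It carries $\partial Z$ into $W'\cup\hat\Delta$. The map $y-x:W'\to P$ extends to $W'\cup\hat\Delta$ by constants on $\hat\Delta_0$ and $\hat\Delta_1$. The composite $f:\partial Z\to P$ is $\varphi_s(\sigma(x,u))-\varphi_s(x)$ on the face $s\in S^{d-4}$, and it is $ue_1$ on the other faces. This is the map of Lemma~\ref{l:cup} for the family $\varphi_s\sigma$, after the substitution $x\mapsto\varphi_s(x)$. The substitution changes neither the degree nor the proof of that lemma.

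The space $(W'\cup\hat\Delta)\cup_\Gamma Z$ maps both to $P\cup_fZ$ and to $\hat{W'}$. Relative to $\hat\Delta$, its cohomology in degree $d-1$ is $H^{d-1}(P)$, and its homology in degree $2d-2$ is spanned by $[Z]$. So $a_k$ and $\omega_k$ have the same pull-back, as do $a_l$ and $\omega_l$. Thus
\[ \Theta=\pm\langle\omega_k\omega_l,z\rangle, \]
where $z\in H_{2d-2}(\hat{W'},\hat\Delta)$ is the image of $[Z]$.

For each $j$, at least one of $\omega_k$ and $\omega_l$ is defined relative to $\hat K_j$, and hence relative to a regular neighborhood of it. By excision, the product comes from a class in $H^{2d-2}(\hat W,\hat K)$. From now on we regard $z$ as an element of $H_{2d-2}(\hat W,\hat K)$.

\emph{Step 2: Exactly one point lies in a bubble.}
We have $W\simeq S^1$, and $K$ has no homology above degree $2d-4$. So $H_{2d-2}(W,K)=0$, and $z$ is determined by its image in
\begin{multline*}
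H_{2d-2}(\hat W,W\cup\hat K)\\
=H_{2d-2}\bigl((\hat V,V)\times(O,\partial O)\bigr)\oplus H_{2d-2}\bigl((O,\partial O)\times(\hat V,V)\bigr).
\end{multline*}
By the Torelli property, the two components lift to classes $z_1$ on $\hat V\times(O,\partial O)$ and $z_2$ on $(O,\partial O)\times\hat V$. We choose the lifts to preserve K\"unneth degrees, so that their degrees in $\hat V$ are at least $d-1$. Then $z=z_1+z_2$.

\emph{Step 3: Contraction.}
Identify $H_*(O,\partial O)$ with $H_*(X,\bV)$. If $c$ is a cycle of positive degree in $\bV$, let $\cone(c)\in H_*(X,\bV)$ be the unique class with boundary $c$. On $\hat V\times O$, the K\"unneth theorem gives
\[ \omega_k=\sum_{\alpha\in\{1,a,b,b'\}}\alpha\otimes\lambda^k_\alpha,\qquad
\lambda^k_\alpha\in H^*(X\setminus V_k,\,\bV\setminus V_k). \]
No class $\alpha$ of degree $d-1$ occurs, because the relative group vanishes in degree $0$. By restricting to $V\times O$, we see that $\lambda^k_a$, $\lambda^k_b$ and $\lambda^k_{b'}$ evaluate on absolute cycles as the linking numbers with $C_k$, $S_k$ and $S'_k$, up to sign. The same holds for $\omega_l$.

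Now evaluate a term $\alpha\alpha'\otimes\lambda^k_\alpha\lambda^l_{\alpha'}$ of the product on $z_1$. If $\alpha$ or $\alpha'$ is $1$, then $\alpha\alpha'$ has degree at most $d-2$, and the value is $0$. Otherwise $\alpha\alpha'$ vanishes on $V$, so the cycle $c=c(\alpha\alpha')$ is defined. It is either zero or of degree $1$ or $d-2$. Under \eqref{e:shift}, the class $z_1$ corresponds to the chain $(x,\sigma(x,u))$ in $(V,\partial V)\times(X,\bV)$, whose boundary is the graph of $t$ minus the graph of the identity. Its slant product with the dual of $c$ therefore has boundary $\pm(tc-c)$. So the value is
\begin{equation}\label{e:term}
\pm\bigl\langle\lambda^k_\alpha\lambda^l_{\alpha'},\ \cone(tc)-\cone(c)\bigr\rangle.
\end{equation}
The calculation for $z_2$ is the same with $x$ and $y$ exchanged. This replaces $t$, $k$ and $l$ by $t^{-1}$, $-k$ and $-l$.

\emph{Step 4: Only one term survives.}
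Let $c$ be one of $C_i$, $S_i$ and $S'_i$, with $i\ne k,l$. If $c$ is null-homotopic in $X\setminus(V_k\cup V_l)$, then $\cone(c)$ is represented by a disk there, and both classes $\lambda$ pull back to the disk relative to its boundary. They have positive degree, so their product vanishes on it.

By Lemma~\ref{l:brunnian}(2), we get a contribution only if one of the sets
\[ \{0,n,3n\},\quad\{1,n,3n\},\quad\{-3n,-n,0\},\quad\{-3n,-n,-1\} \]
is a translate of $\{0,p,3p\}$. Their gaps are $(n,2n)$, $(n-1,2n)$, $(2n,n)$ and $(2n,n-1)$, while the required gaps are $(p,2p)$. This leaves only the first set, with $n=p$. In particular $\Theta=0$ if $n\ne p$.

Let $n=p$. By Lemma~\ref{l:brunnian}(3), only $\cone(C)$ can contribute to \eqref{e:term}, and then $\alpha,\alpha'\in\{b,b'\}$. The class $\cone(C)$ is represented by a punctured torus in $X\setminus(V_k\cup V_l)$ whose generating loops are meridians of $S_k$ and $S'_l$. The classes $\lambda^k_{b'}$ and $\lambda^l_b$ vanish on both loops, while $\lambda^k_b$ and $\lambda^l_{b'}$ form the dual basis up to sign. So the only non-zero term has $(\alpha,\alpha')=(b,b')$. By \eqref{e:borromean}, its value is $\pm1$.
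\end{proof}

\subsection{Back to the closed manifold}

Choose an embedded loop in $M$ that is $C^1$-close to the closed $g_0$-geodesic of $t$, and let $T\cong S^1\times D^{d-1}$ be a tubular neighborhood. The preimage of $T$ in $X$ is a locally finite, disjoint union of tubes $\R\times D^{d-1}$. One of them, the \emph{central} tube, is invariant under $t$. The group $\langle t\rangle$ permutes the others freely, because it is the whole stabilizer of its axis.

A compactly supported isotopy of $N$ moves any placement of $V$ into the interior of the central tube without changing its type. Then $V$ embeds in $M$, and $\beta_s$ extends by the identity to a diffeomorphism $\psi_s$ of $M$. Let $\widetilde\psi_s$ be the lift that is the identity outside of the tubes. It commutes with all deck transformations, so $\psi_s$ is homotopic to the identity along $g_0$-geodesics. It agrees with $\varphi_s$ on the central tube, but it also acts on the other tubes.

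\begin{lemma}\label{l:squeeze}
Let $g\in\cC(M)$, and let $\sigma$ be a flattening of $\sigma_g$. Then the families $\sigma_{(\psi_s)_*g}$ and $\varphi_s\sigma$ are homotopic through tame path systems.
\end{lemma}

\begin{proof}
The first family is $\widetilde\psi_s\sigma_g$. Identify each non-central tube with $\R\times D^{d-1}$ by a deck transformation, compatibly with the free action of $t$. For $0<\epsilon\le1$, replace $\widetilde\psi_s$ on each such tube by the map
\[ x\mapsto\epsilon\,\widetilde\psi_s(x/\epsilon) \]
on $\R\times\epsilon D^{d-1}$, extended by the identity. This map moves points a $g_0$-distance of $O(\epsilon)$, uniformly in $s$ and in the tube. So we obtain an Alexander isotopy from $\widetilde\psi_s$ at $\epsilon=1$ to $\varphi_s$ at $\epsilon=0$. It consists of homeomorphisms that commute with $t$ and have uniformly bounded displacement. By Lemma~\ref{l:tame}, it gives a tame homotopy from $\widetilde\psi_s\sigma_g$ to $\varphi_s\sigma_g$.

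Finally, $\varphi_s$ is the identity for large $r$, so it preserves tameness. Applying it to the flattening homotopy joins $\varphi_s\sigma_g$ to $\varphi_s\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:components}]
Let $d\ge5$. Let $\psi_i$ come from a Hopf vertex placed with type $2i+1$. By flattening, $\eta_{2j+1}$ defines a locally constant function on $\cC(M)$ for each $j\ge1$. By Lemma~\ref{l:squeeze} and Proposition~\ref{p:eta}, its values at $(\psi_i)_*g$ and at $g$ differ exactly when $i=j$. So these functions separate the listed metrics.

Let $d=4$. Let $\psi_i$ come from a Borromean vertex placed with type $(i+1,3i+3)$. Fix $g$. The value of $\Theta_{j+1,3j+3}$ on the flattened pair $(\sigma_g,\sigma_{g'})$ is a locally constant function of $g'$ that vanishes at $g$. By Lemma~\ref{l:squeeze} and Proposition~\ref{p:theta}, it is non-zero at $(\psi_i)_*g$ exactly when $i=j$. Again these functions separate the listed metrics.
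\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rank}]
Let $\psi^p$ come from a Borromean vertex placed with type $(p,3p)$. Given a based $(d-4)$-sphere in $\cC(M)$, flatten its path systems and apply $\Theta_{n,3n}$. This defines the homomorphism, and Lemma~\ref{l:squeeze} and Proposition~\ref{p:theta} give its values. The spheres $(\psi^p_s)_*g$ lie in the orbit of $g$, and hence in every invariant subspace that contains $g$.
\end{proof}

\begin{remark}
The topology of $\cC(M)$ entered only through Lemmas~\ref{l:geodesic} and~\ref{l:tame}, which need no more than uniform convergence of the metric tensors. So both theorems also hold in the $C^0$ topology.
\end{remark}

\end{document}
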